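\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Complete reducibility for quantum symmetric pairs]{Generalized $q$-Onsager algebras and\\ complete reducibility for quantum symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite dimensional representations of the coideal subalgebra of $U_q(\g)$ attached to a symmetric pair $(\g,\fk)$ are studied, for $\g$ simple, $\fk$ semisimple and $q$ generic. Each of them is completely reducible, except for the pairs $(so_{2n+1},so_r\oplus so_{2n+1-r})$, $3\le r\le n$, and $(f_4,sp_6\oplus sl_2)$, for which counterexamples are given. Outside these exceptions, all irreducible representations are classified. The representations of classical type are classified for the exceptions as well. The proofs rely on the boundary parameters and the coaction of a generalized $q$-Onsager algebra, onto which the coideal subalgebra projects.
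\end{abstract}

\maketitle

\section{Introduction}

A symmetric pair $(\g,\fk)$ has a quantum analogue in which $U(\fk)$ is replaced by a coideal subalgebra $\cB$ of $U_q(\g)$ \cite{Le99,Ko}. These algebras, also called $\imath$quantum groups, appear in harmonic analysis, in the theory of canonical bases and as symmetries of integrable systems with a boundary (see \cite{Wang} for a survey).

Two basic questions about them have remained open in general. Are their finite dimensional representations completely reducible when $\fk$ is semisimple? What are the irreducible ones? The usual methods do not apply directly, because $\cB$ is not a Hopf algebra and has no evident triangular decomposition.

On one hand, answers are known for a few series, for all $q$ that are not roots of unity. For $(sl_n,so_n)$, Iorgov and Klimyk \cite{IK} proved complete reducibility and classified the irreducible representations; see also \cite{We}. Besides deformations of $so_n$-modules, their list contains {\it non-classical} representations, which are singular at $q=1$. Irreducible representations were also classified by Molev for $(sl_{2n},sp_{2n})$ \cite{Mo} and by Kolb and Stephens for $(so_{2n},so_{2n-1})$ \cite{KS}.

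On the other hand, there are general results for restricted classes of modules. Letzter studied unitary modules and Cartan subalgebras \cite{Le00,Le19}. Watanabe classified classical weight modules in several types \cite{Wa1} and characterized the modules that come from $U_q(\g)$ \cite{Wa2}. To our knowledge, no result covers arbitrary finite dimensional modules for a general pair.

In this letter, we use an idea from the work of Baseilhac and Belliard on boundary Toda field theories \cite{BB}. They observed that the elements $c_ie_iq_i^{h_i/2}+\overline c_if_iq_i^{h_i/2}+w_iq_i^{h_i}$ satisfy the relations of a generalized $q$-Onsager algebra for certain special non-zero values of the $w_i$. More generally, thanks to a coaction, the $w_i$ can be replaced by any representation of that algebra. We show that $\cB$ projects onto a generalized $q$-Onsager algebra, and that three choices of boundary parameters control its representation theory: zero, Clifford generators, and the special values of \cite{BB}.

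For generic $q$, this settles the first question for every pair with $\g$ simple and $\fk$ semisimple. The answer is positive except in type BI of rank at least three and in type FI. The second question is settled whenever the first has a positive answer. In the two exceptional types we classify the modules of classical type only. The precise statement opens Section 3.

\section{Generalized $q$-Onsager algebras inside quantum symmetric pairs}

Let $\K$ be an algebraically closed field containing $\C(q)$. Fix $q^{1/2}\in\K$ and $\iota=\sqrt{-1}$. Let $\g$ be a simple Lie algebra with simple roots $\al_i$ ($i\in I$), Cartan matrix $(a_{ij})$, root lattice $Q$ and fundamental weights $\omega_i$. Short roots have square length $2$. We write $q_i=q^{(\al_i,\al_i)/2}$ and $\la_i=2(\la,\al_i)/(\al_i,\al_i)$. The algebra $U=U_q(\g)$ has generators $E_i,F_i,k_\mu$ ($\mu\in Q$), with $k_i=k_{\al_i}$ and
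\[
\Delta(E_i)=E_i\ot1+k_i\ot E_i,\qquad \Delta(F_i)=F_i\ot k_i^{-1}+1\ot F_i .
\]
The subalgebra generated by the $E_i$ and $k_\mu$ is $U^{\ge0}$. The simple module with dominant highest weight $\la$ is $V(\la)$, with highest vector $v_\la$. Lusztig's operators $T''_{i,1}$ \cite{Lu} are denoted $T_i$.

\begin{defn}\cite{Le99,Ko}
Let $(X,\tau)$ be the Satake diagram of a symmetric pair $(\g,\fk)$ with $\fk\neq\g$ semisimple. Let $w_X$ be the longest element of the Weyl group of $X$, $\theta=-w_X\tau$, and $Q^\theta$ the fixed lattice. Let $\cM$ be generated by $E_j$ $(j\in X)$ and $k_\mu$ $(\mu\in Q^\theta)$. The algebra $\cB\subset U$ is generated by $\cM$ and
\[
B_j=F_j\quad(j\in X),\qquad B_i=F_i+c_iY_ik_i^{-1},\quad Y_i=T_{w_X}(E_{\tau i})\quad(i\notin X),
\]
where $c_i=c_{\tau i}\ne0$.
\end{defn}

All choices of the $c_i$ are related by rescaling the $E_i,F_i$ with $i\notin X$. We take $c_i=q_i^{-1}$. The following facts are proved in \cite[Sections 4--7 and 10]{Ko}.
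\begin{itemize}
\item[(F1)] $\cB$ is a right coideal, and $\Delta(B_i)-B_i\ot k_i^{-1}\in\cM\ot U$. Up to a non-zero scalar, $Y_i$ is an iterated $q$-commutator of $E_{\tau i}$ with elements $E_l$, $l\in X$.
\item[(F2)] If the monomials $F_w$, for $w$ in some set of words, form a basis of $U^-$, then the corresponding monomials $B_w$ form a basis of $\cB$ as a left or right $\cM$-module.
\item[(F3)] Over $\cM$, the defining relations of $\cB$ are
\[
k_\mu B_i=q^{-(\mu,\al_i)}B_ik_\mu,\qquad [E_j,B_i]=\delta_{ij}\frac{k_j-k_j^{-1}}{q_j-q_j^{-1}},
\]
and one relation for each $i\neq j$. It expresses the $q$-Serre polynomial in $B_i,B_j$ as an $\cM$-combination of words of weight less than $(1-a_{ij})\al_i+\al_j$. By (F2), any valid identity of this shape can be used.
\item[(F4)] Let $A=\C[q]_{(q-1)}$, let $U_A$ be the $A$-algebra generated by $E_i$, $F_i$, $k_\mu$, $(k_\mu-1)/(q-1)$, and let $\cB_A=\cB\cap U_A$. Then $\cB_A/(q-1)\cB_A\cong U(\fk)$.
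\end{itemize}
The image of $B_i$ in $\fk$ is denoted $b_i$.

Set $J=\{i\in I:\theta\al_i=-\al_i\}$. These are the nodes outside $X$ that are fixed by $\tau$ and not linked to $X$. If $J$ contains a double bond, let $J_0$ be the set of its long nodes. Otherwise let $J_0=J$. The list in Appendix A shows two things. First, if $J\neq\emptyset$ then $J_0$ is connected, has at least two nodes, and $a_{ij}$ is odd for all linked $i,j\in J_0$. Second, if $\tau i\ne i$ for some $i\notin X$, then $X=\emptyset$ and $a_{i,\tau i}=0$.

For $i\in J$, $z\in\K^*$ and $m\geq0$, put
\[
\br z_i=\frac{z-z^{-1}}{q_i-q_i^{-1}},\qquad [n]_i=\br{q_i^n}_i,\qquad
f_{i,m}(x,y)=\det\big(x-B_i-yk_i^{-1}\big)\big|_{V_m},
\]
where $V_m$ is the simple module of dimension $m+1$ for the node $i$. Then, as in \cite{Koo},
\begin{equation}\label{eig}
f_{i,m}(x,\br z_i)=\prod_{l=m,m-2,\dots,-m}\big(x-\br{zq_i^l}_i\big).
\end{equation}
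Indeed, this is immediate for $m\le 1$. It follows for all $m$ from $V_m\ot V_1=V_{m+1}\oplus V_{m-1}$ and $\Delta(B_i+yk_i^{-1})=(B_i+yk_i^{-1})\ot k_i^{-1}+1\ot B_i$. So $f_{i,m}$ is the product of the factors
\begin{equation}\label{fac}
x^2-(q_i^l+q_i^{-l})xy+y^2-[l]_i^2,\qquad 0<l\le m,\quad l\equiv m \bmod 2,
\end{equation}
with an extra factor $x-y$ when $m$ is even. Below, $x$ and $y$ act on algebra elements or linear maps as left and right multiplication by the $i$-th generator.

\begin{defn}\cite{BB}
The generalized $q$-Onsager algebra $O_q(J)$ has generators $\mathsf A_i$, $i\in J$, and relations $f_{i,-a_{ij}}(x,y)\,\mathsf A_j=0$ for $i\neq j$.
\end{defn}

The following extends the coaction of \cite{BB} to an arbitrary Satake diagram.

\begin{prop}\label{coact}
For $i\in J$ and every $j\in I\setminus\{i\}$,
\begin{equation}\label{rel}
f_{i,-a_{ij}}(x,y)\,B_j=0 .
\end{equation}
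There is a homomorphism $\pi:\cB\to O_q(J)$ that sends $B_i$ to $\mathsf A_i$ for $i\in J$ and agrees with the counit on $\cM$ and on the other $B_j$. If $W$ is an $O_q(J)$-module and $V$ is a $U$-module, then $W\ot V$ is a $\cB$-module on which
\begin{equation}\label{act}
B_i\mapsto \mathsf A_i\ot k_i^{-1}+1\ot B_i\qquad(i\in J),
\end{equation}
while every other generator $b$ acts as $1\ot b$.
\end{prop}

\begin{proof}
Consider the action $\ad(a)u=a_{(2)}uS^{-1}(a_{(1)})$ of $U$ on itself. For $i\in J$,
\[
B_iu=\ad(B_i)u+\big(\ad(k_i^{-1})u\big)B_i .
\]
By the $q$-Serre relations, $F_j$ and $E_jk_j^{-1}$ each generate a copy of $V_{-a_{ij}}$ under the node $i$. By the Cayley--Hamilton theorem over $\K[y]$, both are killed by $f_{i,-a_{ij}}(x,y)$. Now $B_i$ commutes with $\cM$, and $a_{i,\tau j}=a_{ij}$. For $j\notin X$, (F1) gives $Y_jk_j^{-1}\in\cM E_{\tau j}k_{\tau j}^{-1}\cM$. This proves (\ref{rel}).

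We check the relations (F3) for $\pi$. The first two are clear. For $i,j\in J$ use (\ref{rel}). If neither node is in $J$, then $\pi$ is the counit on the whole relation. If exactly one is in $J$, the relation has non-zero weight for the $k_\mu$, $\mu\in Q^\theta$. Each of its terms then contains some $E_l$ or $B_l$ with $l\notin J$, and is sent to zero. The last claim follows from (F1) by applying $(\pi\ot\mathrm{id})\Delta$.
\end{proof}

Three $O_q(J)$-modules will be needed. Let $\cC$ be the semisimple algebra with generators $\gamma_i$ ($i\in J_0$) and relations $\gamma_i^2=1$, $\gamma_i\gamma_j=(-1)^{a_{ij}}\gamma_j\gamma_i$. Put $w_i=\br{\iota q_i^{1/2}}_i$ and define
\[
\begin{array}{lll}
W_{\rm I}=\K: & \mathsf A_i\mapsto0; &\\
W_{\rm S}=\cC: & \mathsf A_i\mapsto[\tfrac12]_i\,\gamma_i\quad(i\in J_0), & \mathsf A_i\mapsto0\quad(i\notin J_0);\\
W_{\rm N}=\K: & \mathsf A_i\mapsto w_i, & \text{when } J=J_0 .
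\end{array}
\]
The relations hold because the factor $l=1$ of (\ref{fac}) vanishes at $x=-y=\pm[\frac12]_i$ and at $x=y=w_i$. The $w_i$ are the special boundary parameters of \cite{BB}. The module $W_{\rm S}$ is a $q$-analogue of the generalized spin representations of \cite{HKL}.

The modules $W\ot V(\la)$ have a simple presentation. For $W=W_{\rm I}$ it is due to Watanabe \cite{Wa2}.

\begin{prop}\label{univ}
The $\cB$-module $W\ot V(\la)$ is generated by $W\ot v_\la$. A linear map $\varphi$ from $W\cong W\ot v_\la$ to a $\cB$-module $M$ extends to a homomorphism if and only if
\begin{gather*}
E_j\varphi=0\quad(j\in X),\qquad k_\mu\varphi=q^{(\mu,\la)}\varphi\quad(\mu\in Q^\theta),\\
B_j^{\la_j+1}\varphi=0\quad(j\notin J),\qquad f_{i,\la_i}(x,y)\,\varphi=0\quad(i\in J).
\end{gather*}
\end{prop}

\begin{proof}
Let $\widetilde V(\la)$ be the Verma module, for any weight $\la$. Since $\Delta(B_i)-1\ot F_i\in U\ot U^{\geq0}$, the vector $B_w(u\ot v_\la)$ equals $u\ot F_wv_\la$ up to terms of higher weight in the second factor. By (F2),
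\[
W\ot\widetilde V(\la)\cong\cB\ot_{\cM}(W\ot v_\la).
\]
This accounts for the first two conditions. Applied to the Verma submodules of $\widetilde V(\la)$, it also shows that the kernel of $W\ot\widetilde V(\la)\to W\ot V(\la)$ is generated by the subspaces $W\ot F_j^{\la_j+1}v_\la$.

If $j\notin J\cup X$, then $Y_j$ kills all $F_j^nv_\la$, because its weight is not a multiple of $\al_j$. So $u\ot F_j^nv_\la=B_j^n(u\ot v_\la)$ for all $j\notin J$. If $i\in J$ and $m=\la_i$, then $f_{i,m}(B_i+yk_i^{-1},y)v_\la$ equals $F_i^{m+1}v_\la$ plus a $\K[y]$-combination of the $F_i^nv_\la$ with $n\le m$. This combination vanishes by the Cayley--Hamilton theorem in $V_m$. Substituting $y=\mathsf A_i$ gives the last condition.
\end{proof}

We turn to the spectrum of the $B_i$ on an arbitrary module. A {\it string} for $i\in J$ is a set $\{\br{zq_i^n}_i:n\in\Z\}$. Since $\br z_i=\br{z'}_i$ means $z'\in\{z,-z^{-1}\}$, the strings partition $\K$. The string is called {\it integral} for $z=1$ and {\it spin} for $z=q_i^{1/2}$. For $z=\pm\iota q_i^{1/2}$ it is denoted $N_\pm$. Note that $N_-=-N_+\neq N_+$.

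\begin{prop}\label{spec}
Let $M$ be a finite dimensional indecomposable $\cB$-module. One of the following holds, the first by convention if $J=\emptyset$.
\begin{itemize}
\item[(I)] Each $B_i$, $i\in J$, is diagonalizable with spectrum in the integral string.
\item[(S)] Each $B_i$, $i\in J$, is diagonalizable. Its spectrum lies in the spin string for $i\in J_0$ and in the integral string otherwise.
\item[(N)] Each $B_i$, $i\in J_0$, is diagonalizable with spectrum in $N_+$ or in $N_-$.
\end{itemize}
In cases {\rm(I)} and {\rm(S)}, let $P_i$ act by $(-1)^n$ where $B_i$ has eigenvalue $[n]_i$ or $[n+\frac12]_i$. Then $P_i$ and $P_j$ anticommute if $i,j$ are linked and both have the spin string. They commute otherwise.
\end{prop}

\begin{proof}
By (\ref{eig}) and (\ref{rel}), $B_j$ maps the generalized eigenspace of $B_i$ for $\br z_i$ into those for $\br{zq_i^l}_i$ with $l\equiv a_{ij}\bmod2$. Also $\cM$ commutes with $B_i$. As $M$ is indecomposable, the spectrum of $B_i$ lies in a single string. Unless this string is $N_\pm$, the sign $(-1)^n$ is a well defined function of $\br{zq_i^n}_i$. It gives a polynomial $P_i$ in $B_i$ such that
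\[
P_iB_jP_i^{-1}=(-1)^{a_{ij}}B_j .
\]

Let $i,j\in J$ with $a_{ij}$ odd, and assume that the string of $i$ is not $N_\pm$. Then $B_j$ is conjugate to $-B_j$, so the string of $j$ is stable under negation. Since $-\br z_j=\br{z^{-1}}_j$, this forces $z^2\in q_j^{\Z}$. Hence the string of $j$ is integral or spin.

We claim that $B_j$ is diagonalizable. The map $z\mapsto\br z_j$ is injective and has non-zero derivative on $q_j^{\Z/2}$. So there is a unique operator $\mathbf z$ with spectrum in $q_j^{\Z/2}$ and $\br{\mathbf z}_j=B_j$, and it is a polynomial in $B_j$. Let $\beta$ be a component of $B_i$ between two generalized eigenspaces of $\mathbf z$. On such a component, at most one factor of (\ref{eig}) in the relation $f_{j,-a_{ji}}(x,y)B_i=0$ is not invertible. Up to a unit, this factor gives $\mathbf z\beta=q_j^l\beta\mathbf z$. So the unipotent part $\mathbf z_u$ commutes with $B_i$, hence with $P_i$. But $P_i\mathbf zP_i^{-1}=\mathbf z^{-1}$. Therefore $\mathbf z_u=1$, as claimed.

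Negation preserves the parity of $n$ in the integral string and reverses it in the spin string. So $P_i$ and $P_j$ anticommute if $j$ is spin, and commute if $j$ is integral. If $a_{ji}$ is odd, the same holds with $i,j$ exchanged, so both nodes are of the same kind. If $a_{ji}$ is even, $P_j$ commutes with $B_i$, so $j$ is integral. Moving along the diagram, we get (I) or (S) as soon as one node of $J_0$ has a string other than $N_\pm$.

In the remaining case, take linked $i,j\in J_0$. By (\ref{fac}), the operators $\gamma_i\ot B_i$ and $\gamma_j\ot B_j$ on $\cC\ot M$ satisfy the two relations (\ref{rel}) with $q_i,q_j$ replaced by $-q_i,-q_j$. For these parameters, $N_+\cup N_-$ is the spin string. The argument above used only these two relations, so $B_i$ and $B_j$ are diagonalizable.
\end{proof}

Direct sums of modules of kind (I) or (S) are called {\it classical}. Direct sums of modules of kind (N) are called {\it non-classical}.

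The group $Q^\theta$ has a basis consisting of the $\al_j$, $j\in X$, and one $\al_i-\al_{\tau i}$ for each two-element orbit of $\tau$ outside $X$. Let $e$ be its rank. For such an orbit,
\[
[B_i,B_{\tau i}]=c_i\,\frac{k_{\tau i}k_i^{-1}-k_ik_{\tau i}^{-1}}{q-q^{-1}},
\]
so each basis element belongs to a copy of $U_q(sl_2)$ in $\cB$. The corresponding $k_\mu$ is therefore diagonalizable on $M$, with eigenvalues in $\pm q^\Z$. Its sign is constant if $M$ is indecomposable. For $\sigma\in\{\pm1\}^I$, the automorphism
\[
E_i\mapsto E_i,\qquad F_i\mapsto\sigma_iF_i,\qquad k_i\mapsto\sigma_ik_i
\]
preserves $\cB$ and sends $B_i$ to $\sigma_iB_i$. Twisting by it, we can make the $e$ signs positive and, in case (N), make the strings of all $i\in J_0$ equal to $N_+$. Such a module is said to be of {\it type $1$}. A {\it weight} of it is a joint eigenvalue of the $k_\mu$, $\mu\in Q^\theta$.

The next result plays the role of Casselman's subrepresentation theorem.

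\begin{prop}\label{cover}
Let $M$ be as in Proposition \ref{spec} and of type $1$. In case {\rm(N)}, assume $J=J_0$. Then $M$ is a quotient of a finite direct sum of modules $W\ot V(\la)$, where $W=W_{\rm I},W_{\rm S},W_{\rm N}$ according to the kind of $M$.

Suppose that $J=J_0$, that $M$ is of kind {\rm(S)} or {\rm(N)}, and that its weights are restrictions of elements of a coset $\la_0+Q$ of the weight lattice. Then all the $\la$ can be taken in $\la_0+Q$.
\end{prop}

\begin{proof}
Let $M^\nu$ be the space of vectors of weight $\nu$ killed by the $E_j$, $j\in X$. These spaces generate $M$ and are stable under the $B_i$, $i\in J$. Choose $\la$ restricting to $\nu$. Adding a large multiple of $\sum_{j\notin X}\omega_j$ that lies in $Q$, we make all $\la_j$ with $j\notin X$ large, without changing $\nu$ or the coset of $\la$.

Any linear map $\varphi:W\to M^\nu$ now satisfies the first three conditions of Proposition \ref{univ}. For $j\in X$ the third one follows from $U_q(sl_2)$-theory. For $j\notin J\cup X$ it holds because $B_j$ has non-zero weight, hence is nilpotent. It remains to fulfil the last condition with enough maps $\varphi$ to span $M^\nu$. We use (\ref{eig}).

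In case (I), decompose $M^\nu$ under the commuting operators $P_i$. On a joint eigenspace, choose the $\la_i$, $i\in J$, large with $(-1)^{\la_i}=P_i$. Then $f_{i,\la_i}(B_i,0)$ vanishes on that eigenspace.

In case (S), treat the nodes of $J\setminus J_0$ in the same way. Let $\gamma_i$, $i\in J_0$, act on the resulting eigenspace by $(-1)^{\la_i}P_i$, and take for $\varphi$ any $\cC$-linear map. On the subspace of $W_{\rm S}$ where $\gamma_i=\pm1$ we have $y=[\pm\frac12]_i$. Its image is spanned by eigenvectors of $B_i$ with eigenvalues $[\pm\frac12+l]_i$, $l\equiv\la_i\bmod 2$. For large $\la_i$ these are roots of $f_{i,\la_i}(x,y)$.

In case (N), the roots of $f_{i,\la_i}(x,w_i)$ are $\br{\iota q_i^{n+1/2}}_i$ for $0\le n\le\la_i$. For large $\la_i$ they contain the spectrum of $B_i$, so any $\varphi$ will do.
\end{proof}

\begin{rem}\label{one}
Propositions \ref{coact}--\ref{cover} hold at $q=1$ for $\fk$-modules, with the same proofs. There $f_{i,m}=\prod_l(x-y-l)$, the strings are the cosets of $\Z$ in $\C$, and the nilpotent part of $b_j$ replaces $\mathbf z_u$. Case {\rm(N)} and the signs do not occur. We call a simple $\fk$-module of kind {\rm(S)} a {\it spin} module.
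\end{rem}

\section{Finite dimensional representations revisited}

Let $\varrho$ be the rank modulo $2$ of the matrix $(a_{ij})_{i,j\in J_0}$. All simple $\cC$-modules have dimension $2^{\varrho/2}$, and the sign changes $\gamma_i\mapsto\pm\gamma_i$ permute them transitively. We call a pair {\it exceptional} if it is $(so_{2n+1},so_r\oplus so_{2n+1-r})$ with $3\le r\le n$, or $(f_4,sp_6\oplus sl_2)$.

\begin{thm}
Let $\g$ be simple and $\fk$ semisimple. Every finite dimensional $\cB$-module is the direct sum of a classical and a non-classical module. The latter is zero if $J=\emptyset$.
\begin{enumerate}
\item Classical modules are completely reducible. Reduction at $q=1$ is a dimension preserving bijection from the simple classical modules of type $1$ onto all simple finite dimensional $\fk$-modules. The simple classical modules consist of $2^e$ sign twisted copies of this family.
\item Let the pair be non-exceptional, with $J\neq\emptyset$. Then non-classical modules are completely reducible. The simple ones of type $1$ correspond bijectively to the spin $\fk$-modules, taken up to the automorphisms $b_i\mapsto\pm b_i$ $(i\in J)$. The dimension of such a module is that of the spin module divided by $2^{\varrho/2}$. The simple non-classical modules consist of $2^{e+|J|}$ sign twisted copies of this family.
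\item For each exceptional pair, some finite dimensional $\cB$-module is not completely reducible.
\end{enumerate}
\end{thm}

The first two sentences and the counting of signs follow from Section 2. The three parts are proved in turn.

\subsection{Classical representations}

By Proposition \ref{cover}, it suffices to study a finite direct sum $\mathbb V$ of modules $W_{\rm I}\ot V(\la)$ and $W_{\rm S}\ot V(\la)$. It is defined over $\C(q^{1/2})$, so its decomposition does not depend on the algebraically closed field $\K$. We may therefore assume that $\K$ contains $R=\C[[\hbar]]$, with $q^{1/2}=e^{\hbar/2}$. The argument below is that of Tits' deformation theorem.

In (F2), choose the words so that the $F_w$ form an $A$-basis of $U^-\cap U_A$. Then the $B_w$ form a basis of $U_A$ over $U^{\ge0}\cap U_A$. It follows that $\cB_A$ is generated by the $B_i$, the $E_j$ ($j\in X$), and the $k_\mu$, $(k_\mu-1)/(q-1)$ with $\mu\in Q^\theta$. Since $[\frac12]_i\in R$, formula (\ref{act}) shows that $\cB_A$ preserves the standard $R$-lattice $L$ of $\mathbb V$.

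Let $\mathcal A\subset\operatorname{End}_R(L)$ be the $R$-span of the image of $\cB_A$. It is free of finite rank. By (F4), $\mathcal A/\hbar\mathcal A$ is a finite dimensional quotient of $U(\fk)$. By Weyl's theorem it is a product of matrix algebras. Matrix units lift because $R$ is complete, so $\mathcal A$ is a product of matrix algebras over $R$.

Hence $\mathbb V$ is completely reducible. Its non-isomorphic simple summands correspond bijectively to those of the $\fk$-module $L/\hbar L$, with the same dimensions. The reduction of a simple summand is determined by its character on $\cB_A$, so it does not depend on $\mathbb V$. Any two simple classical modules of type $1$ occur in a common $\mathbb V$, so reduction is injective. By Remark \ref{one}, every simple $\fk$-module is a quotient of some $L/\hbar L$, so reduction is surjective. This proves part (1). Modules of kind (S) reduce to spin modules.

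\subsection{Non-classical representations}

Let the pair be non-exceptional with $J\ne\emptyset$. Then $\g$ is simply laced or of type $G_2$. So $J=J_0$ and each $q_i$ is an odd power of $q$. We compare $\cB$ with the algebra $\cB'$ defined at $q'=-q$, and mark all objects at $q'$ with a prime. For $(sl_n,so_n)$, the role of the change $q\to-q$ is known from Wenzl's work on spin representations \cite{We2}.

Write $Q=Q_J\oplus Q_*$ and $\beta=\beta_J+\beta_*$, where $Q_J$ is spanned by the $\al_i$, $i\in J$, and $Q_*$ by the other simple roots. The lattice $(1+\theta)Q$ lies in $Q_*$ and is orthogonal to $Q_J$. The bilinear form takes even values on it. Choose an ordered basis $(\beta_a)$ of $Q/2Q$ as follows: first a basis of the image of $(1+\theta)Q$, then the $\al_i$ with $i\in J$, then further elements of $Q_*$. Let $\ve$ be the bimultiplicative sign with $\ve(\beta_a,\beta_b)=(-1)^{(\beta_a,\beta_b)}$ for $a>b$ and $\ve(\beta_a,\beta_b)=1$ otherwise. Then
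\begin{equation}\label{eps}
\begin{gathered}
\ve(\al,\beta)\ve(\beta,\al)=(-1)^{(\al,\beta)},\qquad \ve(\al_i,\al_i)=1\quad(i\in J),\\
\ve((1+\theta)Q,Q)=1,\qquad\ve(Q_J,Q_*)=1 .
\end{gathered}
\end{equation}

Fix an integral weight $\la_0$. Let $M$ be a non-classical module of type $1$ whose weights are restrictions of elements $\la_0+\beta$, $\beta\in Q$. Every indecomposable one is of this form for some $\la_0$. By (\ref{lat}) in Appendix A, a weight determines $\beta$ modulo $Q_J+(1-\theta)Q$. So by (\ref{eps}), the signs $\eta_l=\ve(\beta_*,\al_l)$ are well defined operators on $M$. Put $u_l=-\ve(\al_l,\al_l)(-1)^{(\al_l,\la_0)}$. For a finite dimensional $\cC$-module $S$, define on $S\ot M$
\begin{equation}\label{tw}
\begin{aligned}
B_i'&=\gamma_i\ot B_i\eta_i\quad(i\in J),& E_j'&=u_j\ot E_j\eta_j(-1)^{(\al_j,\beta)}\quad(j\in X),\\
B_j'&=1\ot B_j\eta_j\quad(j\notin J),& k_\mu'&=1\ot k_\mu(-1)^{(\mu,\la_0+\beta)}\quad(\mu\in Q^\theta).
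\end{aligned}
\end{equation}

\begin{prop}\label{twist}
There are parameters $c'_j=c'_{\tau j}$, independent of $\la$ and equal to $(q_j')^{-1}$ for $j\in J$, with the following property. For $S=\cC$ and $M=W_{\rm N}\ot V(\la)$ with $\la\in\la_0+Q$, the operators (\ref{tw}) define a $\cB'$-module isomorphic to $W'_{\rm S}\ot V'(\la)$.
\end{prop}

\begin{proof}
On the vectors of weight $\la_0+\beta$ in $V(\la)$, set
\[
E'_l=u_l\,\ve(\al_l,\beta)E_l,\qquad F'_l=\ve(\beta,\al_l)F_l,\qquad k'_l=(-1)^{(\al_l,\la_0+\beta)}k_l .
\]
By the first identity of (\ref{eps}), these operators satisfy the relations of $U_{-q}(\g)$. They turn $V(\la)$ into $V'(\la)$.

The same identity shows that a $q'$-commutator of primed operators is the corresponding $q$-commutator, multiplied by a constant and by $\ve(\text{its weight},\beta)$. By (F1), $Y'_j$ is a constant multiple of $\ve(\theta\al_j,\beta)Y_j$, and $\ve(\theta\al_j,\beta)=\ve(\al_j,\beta)$. Thus
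\[
Y'_jk_j'^{-1}=d_j\,\ve(\beta,\al_j)\,Y_jk_j^{-1},
\]
where $d_j\neq0$ depends only on $\la_0$. For $j\in J$ one finds $d_j=-1$. For $\tau j\neq j$ one finds $d_j=-\ve(\al_{\tau j},\al_{\tau j})(-1)^{(\al_j+\al_{\tau j},\la_0)}$. This equals $d_{\tau j}$, because $\ve(\al_j,\cdot)=\ve(\al_{\tau j},\cdot)$ and $(\al_j,\al_{\tau j})=0$. Taking $c'_j=c_j/d_j$, we obtain $B'_j=\ve(\beta,\al_j)B_j$ on $V'(\la)$ for all $j$.

For $j\notin J$ we have $\ve(\beta,\al_j)=\eta_j$. So all generators other than the $B'_i$, $i\in J$, act on $W'_{\rm S}\ot V'(\la)$ by (\ref{tw}). For $i\in J$, note that $[\frac12]'_i=\pm w_i$. After changing the signs of some $\gamma_i$, which does not change the regular module $\cC$, formula (\ref{act}) becomes
\[
B'_i=(-1)^{(\al_i,\beta)}w_i\,\gamma_i\ot k_i^{-1}+\ve(\beta,\al_i)\,1\ot B_i .
\]
Define $\gamma^\al\in\cC$ for $\al\in Q_J/2Q_J$ by $\gamma^{\al_i}=\gamma_i$ and $\gamma^\al\gamma^{\al'}=\ve(\al,\al')\gamma^{\al+\al'}$. Let $G$ act by $\gamma^{\beta_J}\ot1$ on the weight $\la_0+\beta$. It commutes with the other generators. Moreover
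\[
(\gamma^{\beta_J})^{-1}\gamma_i\gamma^{\beta_J}=(-1)^{(\al_i,\beta_J)}\gamma_i,\qquad
(\gamma^{\beta_J+\al_i})^{-1}\gamma^{\beta_J}=\ve(\beta_J,\al_i)\gamma_i ,
\]
and $(-1)^{(\al_i,\beta_*)}=\eta_i$ by (\ref{eps}). Hence $G^{-1}B_i'G=\gamma_i\ot(B_i+w_ik_i^{-1})\eta_i$, which is (\ref{tw}).
\end{proof}

We now prove part (2). The construction (\ref{tw}) commutes with direct sums and quotients. By Propositions \ref{cover} and \ref{twist}, $S\ot M$ is therefore a $\cB'$-module of kind (S) and type $1$, for all $S$ and $M$ as above.

The operators (\ref{tw}) generate the whole image of $\cC\ot\cB$ in $\operatorname{End}(S\ot M)$. Indeed, the $k'_\mu$ separate the weights, so all the sign operators are polynomials in them. Since $N_+\cap N_-=\emptyset$, both $\gamma_i\ot1$ and $1\ot B_i$ are polynomials in $\gamma_i\ot B_i$. The same polynomials can be used for any two such modules. So submodules and homomorphisms are the same for $\cB'$ and for $\cC\ot\cB$.

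By part (1) for $\cB'$, the module $S\ot M$ is completely reducible. Hence so is $M$. By Proposition \ref{cover}, each simple $\cB'$-module of kind (S) and type $1$, with weights in the given class, is a quotient of some $W'_{\rm S}\ot V'(\la)$ with $\la\in\la_0+Q$. It is thus of the form $S\ot M$ for a unique pair of simple modules $(S,M)$. The automorphisms $B'_i\mapsto\pm B'_i$, $i\in J$, leave $M$ unchanged and permute the simple modules $S$ transitively. They reduce to $b_i\mapsto\pm b_i$. Together with part (1), this proves part (2).

\begin{rem}
For $(sl_n,so_n)$ we recover the lists of \cite{IK} at generic $q$. For $(e_8,so_{16})$ one has $2^{\varrho/2}=16$, and the spin module of dimension $16$ gives $W_{\rm N}$. For $(g_2,sl_2\oplus sl_2)$ there are two spin modules of dimension $2$. They give two one-dimensional modules of type $1$, matching the two special values of the boundary parameter found in \cite{BB} at the short node of a triple bond.
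\end{rem}

\subsection{The exceptional pairs}

Nodes are numbered as in Appendix A. For $so_{2n+1}$ with $r=n$ we have $\cB=O_q(I)$. Let $B_i$ act by the scalar $w_i$ for $i<n$, and let $B_n$ be any matrix. The relations hold because $f_{n-1,1}(w_{n-1},w_{n-1})=0$ and $x-y$ divides $f_{n,2}$. A Jordan block then gives a module that is not completely reducible.

In the other cases we use the following data, with $m=n-r\geq1$ in type BI.
\[
\begin{array}{c|c|c|c|c|c|c}
 & J' & i & \Lambda & V & W & z\\ \hline
{\rm BI} & \{1,\dots,r-1\} & r-1 & \{r-1,\dots,n\} & V(\omega_1) & W_{\rm N}\ot V_+^{\ot m} & \iota q_i^{m+1/2}\\
{\rm FI} & \{3,4\} & 3 & \{2,3\} & V(\omega_4) & V_+ & q
\end{array}
\]
Here $V_+\subset V$ is generated by the highest vector under the nodes of $J'$. It has dimension $r$, respectively $3$. We regard $W$ and $W\ot V_+$ as $O_q(J')$-modules through (\ref{act}). They become $\cB$-modules through $\pi$ in type BI. In type FI we let $B_1,B_2$ act by the scalars $w_1,w_2$, which is allowed by the same check as above. Proposition \ref{univ} gives a surjection of $\cB$-modules $W\ot V\to W\ot V_+$.

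\begin{prop}
This surjection does not split.
\end{prop}

\begin{proof}
Let $\mathcal L$ be generated by $\cM$ and the $B_l$, $l\in\Lambda$. Let $\chi_t$ be the one-dimensional $\mathcal L$-module on which $B_i=\br t_i$ and the other generators act as on $W$. By (\ref{eig}), $B_i$ is diagonalizable on $W$ and on $W\ot V_+$, so both are direct sums of modules $\chi_t$. Its eigenvalues on $W$ are $\br{\iota q_i^{l+1/2}}_i$, $0\le l\le m$, in type BI, and $0,\pm1$ in type FI. The module $\chi_{zq_i}$ occurs in $W\ot V_+$.

Suppose that the surjection splits. By the Krull--Schmidt theorem, $\chi_{zq_i}$ is a direct summand of some $\chi_t\ot V'$, where $\chi_t\subset W$ and $V'$ is a simple constituent of $V$ for the nodes of $\Lambda$. The highest weight $\la'$ of $V'$ has $\la'_i\in\{0,1\}$. The value $1$ occurs only for the vector representation in type BI, and for the four-dimensional one in type FI. The highest vector generates $\chi_t\ot V'$ and is killed by $f_{i,\la'_i}(B_i,\br t_i)$. By the list of eigenvalues, $\la'_i=1$ and $\chi_t=\chi_z$.

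So there are a vector $u$ and a covector $\xi$ of $\chi_z\ot V'$, both transforming as $\chi_{zq_i}$, with $\xi(u)\neq0$. For the node $i$, the module $V'$ consists of singlets and two doublets $(v_1,v_2=F_iv_1)$ and $(v_{-2},v_{-1}=F_iv_{-2})$. Both $u$ and $\xi$ are supported on the doublets; let $u_a,\xi_a$ be their coordinates. On each doublet, $B_i$ and its spectral projector for $\br{zq_i}_i$ are
\begin{equation}\label{proj}
\begin{pmatrix}\br z_iq_i^{-1}&1\\1&\br z_iq_i\end{pmatrix},\qquad
\frac1{z+z^{-1}}\begin{pmatrix}z^{-1}&1\\1&z\end{pmatrix}.
\end{equation}
It follows that
\begin{equation}\label{pair}
\xi(u)=(z+z^{-1})\big(z^{-1}u_2\xi_2+z\,u_{-2}\xi_{-2}\big).
\end{equation}

In type FI, $(v_2,v_{-2}=F_2v_2)$ is a doublet for the node $2$, on which $u$ and $\xi$ have the eigenvalue $w_2$. Apply (\ref{proj}) to this node with $z$ replaced by $\iota q_2^{-1/2}$. This gives $u_{-2}\xi_{-2}=-q_2^{-1}u_2\xi_2=-q^{-2}u_2\xi_2$.

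In type BI, put $p=q^2=q_i=q_r$. Let $v_3=F_rv_2$, and define $v_{-3}$ by $F_rv_{-3}=v_{-2}$. These are the highest and lowest vectors of the vector representation for $X$. The operator $T_{w_X}$ fixes $v_{\pm2}$, and $T_{w_X}v_3=tv_{-3}$, $T_{w_X}v_{-3}=t'v_3$. In rank one, $T_l$ sends a highest vector $v$ of weight $a$ to $(-q_l)^aF_l^{(a)}v$, and it sends $F_l^{(a)}v$ to $v$. Along a reduced expression of $w_X$ there are $2m-2$ non-trivial steps at long nodes with $a=1$, and one at the short node with $a=2$. Hence $tt'=p^{2m-1}$. Since $Y_r$ acts as $T_{w_X}E_rT_{w_X}^{-1}$,
\[
B_rv_2=v_3,\qquad B_rv_{-2}=c_rpt'\,v_3,\qquad B_rv_{-3}=v_{-2}+c_rp^{-1}t^{-1}v_2 .
\]
The conditions $B_ru=0$ and $\xi B_r=0$ give $u_{-2}\xi_{-2}=p^{-2m-1}u_2\xi_2$.

In both types $u_{-2}\xi_{-2}=-z^{-2}u_2\xi_2$. Then (\ref{pair}) vanishes, which is a contradiction.
\end{proof}

This proves part (3) and completes the proof of the theorem.

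\section{Discussion}

For generic $q$, we have determined the quantum symmetric pairs with $\g$ simple and $\fk$ semisimple for which Weyl's theorem holds, and classified their finite dimensional representations. Every indecomposable module that does not come from $U_q(\g)$ is detected by the spectrum of the generators of the generalized $q$-Onsager algebra $O_q(J)$.

From the mathematical point of view, three problems are left open here. The first is to parametrize the simple non-classical modules of the exceptional pairs. For BI with $r<n$, Proposition \ref{cover} at least shows that, up to signs, they are quotients of the modules $W_{\rm N}\ot V(\la)$. The second concerns Hermitian pairs, where $\fk$ has a centre and Weyl's theorem fails already at $q=1$. The third is to extend the theorem to algebraic values of $q$ that are not roots of unity, for which the reduction of Section 3.1 is not available.

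From the physical point of view, a $\cB$-module describes degrees of freedom located at a boundary, and $W\ot V$ describes a bulk particle attached to it. For a non-exceptional pair, every finite dimensional boundary multiplet is obtained, up to signs, by such a fusion from at most three elementary ones. It would be interesting to know how the indecomposable modules of Section 3.3 show up in the spectrum of open spin chains.

\section*{Appendix A. Satake diagrams with $\fk$ semisimple}

The following data are read from Araki's list \cite{Ar}, with Bourbaki's numbering. The set $J$ is empty in types AII, BII, CII, DII, EIV and FII. In these types $\tau$ fixes all nodes outside $X$. The split pairs have $X=\emptyset$ and $J=I$. They are AI (of rank at least $2$), BI and DI with $r=n\geq3$, EI, EV, EVIII, FI and G. The remaining pairs are listed below, with $r\ge3$. For $\g$ simply laced, the last column gives $w_X\al_j-\al_j$ modulo $2Q$ for the $\tau$-fixed nodes $j\notin X\cup J$.
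\[
\begin{array}{l|c|c|c}
 & X & J & \\ \hline
{\rm BI},\ r<n & \{r+1,\dots,n\} & \{1,\dots,r-1\} & \\
{\rm DI},\ r\le n-2 & \{r+1,\dots,n\} & \{1,\dots,r-1\} & \al_{n-1}+\al_n\\
{\rm DI},\ r=n-1 & \emptyset & \{1,\dots,n-2\} & \text{none}\\
{\rm EII} & \emptyset & \{2,4\} & \text{none}\\
{\rm EVI} & \{2,5,7\} & \{1,3\} & \al_2+\al_5,\ \ \al_5+\al_7\\
{\rm EIX} & \{2,3,4,5\} & \{7,8\} & \al_2+\al_5,\ \ \al_2+\al_3
\end{array}
\]
For every non-exceptional pair with $J\neq\emptyset$,
\begin{equation}\label{lat}
\{\beta\in Q:\theta\beta=-\beta\}=Q_J+(1-\theta)Q .
\end{equation}
Indeed, let $\theta\beta=-\beta$. The coordinates of $\beta$ outside $X$ are $\tau$-invariant. Modulo the right hand side, we may assume that they vanish, except for coordinates $n_j\in\{0,1\}$ at the $\tau$-fixed nodes $j\notin X\cup J$. Then $2\beta=(1-\theta)\beta=\sum_jn_j(\al_j+w_X\al_j)$. The entries of the last column are independent modulo $2$, so all $n_j$ vanish and $\beta=0$.

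\end{document}
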